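\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NZ}{\mathbb{N}_0}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{A multivariate Prony method up to the generic rank in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $d$-variate exponential sum with $M$ terms has $(d+1)M$ unknowns, but methods that
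factor a Hankel matrix of its lowest order moments need about $2^dM$ of these moments.
We prove that, for every fixed $d$, already $(d+1+o(1))M$ moments of lowest order allow for a
reconstruction in polynomial time. This holds with high probability whenever the terms,
written in homogeneous coordinates, are independent and have bounded densities.
In particular, sums of $n$-th powers of arbitrary, slightly perturbed, real or complex linear forms in
$d+1$ variables can be decomposed in polynomial time up to $1-o(1)$ times the generic Waring rank.
Beyond the generic rank the decomposition is no longer unique.
The method alternates between a Newton type step for the terms already found and a small
Prony step, in which these terms are suppressed by a polynomial with double zeros.
\end{abstract}

\section{Introduction}\label{sect:intro}

In this paper we determine, to leading order, how many low order moments are needed
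to reconstruct a randomly perturbed multivariate exponential sum efficiently. Let
\begin{equation*}
 f(k)=\sum_{j=1}^M\hat f_jz_j^k,\qquad \hat f_j\in\C\setminus\{0\},\quad z_j\in\C^d,
\end{equation*}
be known at the $N=\binom{n+d}{d}$ indices $k\in\NZ^d$ with $\|k\|_1\le n$. Then we can evaluate the functional
\begin{equation*}
 F(p):=\sum_kp_kf(k)=\sum_{j=1}^M\hat f_jp(z_j)
\end{equation*}
at every polynomial $p=\sum_kp_kZ^k$ of total degree at most $n$.

For $d=1$, de~Prony~\cite{Pr} solves the linear equations $F(pZ^\ell)=0$, $\ell=0,\dots,M-1$, for a
polynomial $p$ of degree $M$ and finds the $z_j$ as its roots. This takes $2M$ moments,
one for each unknown.
The generalization by Kunis, Peter, R\"omer, and von der Ohe~\cite{KPRO} obtains the $z_j\in\C^d$ as
common roots of the kernel of a moment matrix. It succeeds for every $f$ if $n\ge2M$, and
much smaller orders suffice for generic parameters~\cite{IK}.
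There is a limit, however. The matrix $(f(k+\ell))_{k,\ell}$ has to divide the order $n$ between rows and columns,
so its rank is at most
\begin{equation}\label{eq:barrier}
 \binom{\lfloor n/2\rfloor+d}{d}=(2^{-d}+o(1))N .
\end{equation}
On the other hand, apart from a few exceptions of small order, a generic sum is determined by its moments as soon as
$M<N/(d+1)$, see~\cite{AH,COV}. To our knowledge, no polynomial time method has been available,
for any fixed $d\ge2$, when $M/N$ is a constant strictly between $2^{-d}$ and $1/(d+1)$.

We cover this whole range. Suppose that some parameters are known approximately and that $p$ has double zeros at
the approximations. Then $g\mapsto F(pg)$ belongs to an exponential sum with coefficients $\hat f_jp(z_j)$, in which
the known terms survive only to second order. A double zero costs $d+1$ linear conditions, and we spend almost all
of the order $n$ on $p$. What is left supports only a very small Hankel matrix. This is enough, because the
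terms $\hat f_jp(z_j)$ turn out to have very different sizes, so that only a thin layer of them matters at any time.
The difficulty is that these sizes depend on $p$, and hence on all earlier steps.
Moreover, the interpolation problem at the known parameters may be exponentially ill-conditioned,
so that the usual perturbation bounds are of no use.

Section~\ref{sect:pre} fixes the random model and the notation. Section~\ref{sect:main} states the main result,
Theorem~\ref{thm:main}, and proves it in three parts. Section~\ref{sub:layers} shows that every layer
that can occur admits interpolation of low degree. Section~\ref{sub:vis} defines the order in which the terms are found and proves that the
relevant quantities are insensitive to errors in the parameters. Section~\ref{sub:alg} gives the algorithm.
Earlier work is discussed in Section~\ref{sect:other}, followed by examples in Section~\ref{sect:ex} and a summary in Section~\ref{sect:sum}.

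\section{Preliminaries}\label{sect:pre}

We fix $d\ge2$ and $\K\in\{\R,\C\}$, and we assume that $n$ is sufficiently large in terms of $d$.
Constants $C,C_0,C_1,C_2$ depend only on $d$, and $C$ may change from line to line. Set
\begin{gather*}
 \beta:=\frac1{9(d+3)},\qquad\gamma:=\frac{\beta}{d+2},\qquad\Lambda:=n^{\gamma},\qquad b:=n^{-\beta},\\
 R:=2^{\lceil bn\rceil},\qquad r:=\exp(-n^\beta\log^3n),\qquad k_0:=\Big\lceil\frac{n^{1-\gamma}}{4d}\Big\rceil .
\end{gather*}
We write $X\lesssim Y$ if $X\le R^{o(1)}Y$, where $o(1)$ is a null sequence depending only on $d$.
Thus $n^C\lesssim1$ and $r^{-C}\lesssim1$. The Euclidean norm is denoted by $|\cdot|$, and $\jp z:=(1+|z|^2)^{1/2}$.

\begin{definition}\label{def:adm}
A random exponential sum with $M$ terms is \emph{admissible} if there are independent random vectors
$a_j=(a_{j,0},\dots,a_{j,d})$ in the unit ball of $\K^{d+1}$, each with a Lebesgue density bounded by $\Lambda$, such that
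\begin{equation*}
 z_j=\frac{(a_{j,1},\dots,a_{j,d})}{a_{j,0}},\qquad|\hat f_j|=\alpha_j^n,\qquad\alpha_j:=|a_{j,0}| .
\end{equation*}
The densities may differ from each other, and the phases of the $\hat f_j$ are arbitrary.
We put $\Omega:=\{z_1,\dots,z_M\}$.
\end{definition}

By a change of variables, $(z_j,\alpha_j)$ has a density bounded by $C\Lambda$ on $\K^d\times[0,1]$.

\begin{remark}\label{rem:waring}
If $\hat f_j=a_{j,0}^n$, then the moments are, up to multinomial factors, the coefficients of the form
\begin{equation}\label{eq:waring}
 \sum_{j=1}^M(a_{j,0}X_0+\dots+a_{j,d}X_d)^n .
\end{equation}
Reconstructing $f$ thus means computing this Waring decomposition or, equivalently, decomposing the symmetric tensor
$\sum_ja_j^{\otimes n}$. For $n\ge5$, a generic complex form has rank $\lceil N/(d+1)\rceil$, see~\cite{AH}.
\end{remark}

Let $\Pi_m$ be the space of complex polynomials in $Z_1,\dots,Z_d$ of total degree at most $m\le n$, and let $N_m:=\dim\Pi_m$.
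We say that $p$ is \emph{singular} at $y$ if $p(y)=0$ and $\nabla p(y)=0$.
For $p\in\Pi_m$, let $p^{\mathrm h}$ be its homogenization of degree $m$, let $\|p\|_m$ be the $L^2$ norm of $p^{\mathrm h}$ for the uniform
probability measure on the unit sphere of $\K^{d+1}$, and put $|p|_m(z):=|p(z)|/\jp z^m$.
By invariance, the reproducing kernel equals $N_m$ on the diagonal of the sphere. Hence
\begin{equation}\label{eq:norms}
 \|p\|_m\le\sup|p|_m\le\sqrt{N_m}\,\|p\|_m ,
\end{equation}
where the supremum is always taken over $\K^d$. In particular, $\|pg\|_{m+k}\lesssim\|p\|_m\|g\|_k$.
By Bernstein's inequality on great circles, $p(z)/\jp z^m$ has Lipschitz constant at most $m\sup|p|_m$ on $\K^d$.

For $y,z\in\K^d$, let $\dist(y,z)$ be the sine of the angle between the lines $\K(1,y)$ and $\K(1,z)$, so that
$\dist(y,z)\le|y-z|\le\jp y\jp z\dist(y,z)$.
The linear polynomial $e_y:=(1+\sum_\nu\bar y_\nu Z_\nu)/\jp y$ satisfies $|e_y|_1(z)^2=1-\dist(y,z)^2$.

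Put $\rho:=b$ if $\K=\R$ and $\rho:=\sqrt b$ if $\K=\C$.
In both cases, the lines within distance $2\rho$ of a given line cover a fraction at most $Cb^d$ of the sphere.
For all $y\in\K^d$ and $k\ge1$ there is a \emph{peak polynomial} $p\in\Pi_k$ with
\begin{equation}\label{eq:peak}
 p(y)=\jp y^k,\qquad\sup|p|_k=1,\qquad|p|_k(z)\le2\mathrm e^{-kb/2}\quad\text{if }\dist(y,z)\ge\rho .
\end{equation}
For $\K=\C$ take $e_y^k$. For $\K=\R$ take $\jp z^k\tau_k\big(e_y(z)/(c\jp z)\big)/\tau_k(1/c)$, where $\tau_k$ is the Chebyshev polynomial and
$c=\sqrt{1-b^2}$. This is a polynomial by parity, and $\tau_k(1/c)\ge(1+b)^k/2$.

\begin{definition}
A finite set $X\subset\K^d$ is \emph{$(k,\kappa)$-interpolating} if for every $z\in X$ there is a
polynomial $L_z\in\Pi_k$ with $L_z(z)=\jp z^k$ and $\sup|L_z|_k\le\kappa$ that vanishes on $X\setminus\{z\}$.
\end{definition}

Multiplication by powers of $e_z$ shows that this property persists when $k$ is increased. We use two further facts.
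\begin{itemize}
\item[(I1)] If $\sup|L_z|_k\le\kappa$ and the matrix $(L_z(y)/\jp y^k)_{z,y\in X}$ differs from the identity by at most $1/(2|X|)$
in each entry, then $X$ is $(k,2\kappa)$-interpolating. This follows from the Neumann series.
\item[(I2)] If $X$ is $(k,\kappa)$-interpolating and $y\in\K^d\setminus X$, then some $g\in\Pi_{k+1}$ vanishes on $X$ and satisfies
$|g|_{k+1}(y)=1$ and $\sup|g|_{k+1}\le1+|X|\kappa/\dist(y,X)$. Here $\dist(y,\emptyset):=1$.
\end{itemize}
For (I2), choose $\lambda_z\in\Pi_1$ with $\lambda_z(y)=0$, $\sup|\lambda_z|_1\le1$, and $|\lambda_z|_1(z)=\dist(y,z)$, and subtract suitable multiples
of the $\lambda_zL_z$ from $e_y^{k+1}$.

\section{Main results}\label{sect:main}

The algorithm in the following theorem is told neither $M$ nor the distributions of the $a_j$.

\begin{thm}\label{thm:main}
For every $d\ge2$ and $\K\in\{\R,\C\}$ there are a constant $C$ and a deterministic algorithm with the following property.
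Let $f$ be an admissible exponential sum with
\begin{equation}\label{eq:M}
 M\le(1-n^{-\gamma})\,\frac1{d+1}\binom{n+d}{d}
\end{equation}
terms. With probability $1-O(n^{-2})$, the following holds for every $\varepsilon=2^{-B}\le n^{-Cn}$.
Given $n$, $B$, and any numbers $\tilde f(k)$ of $O(B)$ bits with $|\tilde f(k)-f(k)|\le\varepsilon$ for $\|k\|_1\le n$,
the algorithm returns $M$ pairs $(y_j,c_j)$ which, after reordering, satisfy
\begin{equation*}
 |y_j-z_j|+|c_j/\hat f_j-1|\le n^{Cn}\varepsilon,\qquad j=1,\dots,M .
\end{equation*}
It uses at most $(nB)^C$ bit operations.
\end{thm}

\begin{corollary}\label{cor:smoothed}
Let $M$ satisfy~\eqref{eq:M}, let $a_1^\circ,\dots,a_M^\circ$ be arbitrary vectors in the unit ball of $\K^{d+1}$, and let
$a_j=a_j^\circ+\sigma\xi_j$ with independent standard Gaussian vectors $\xi_j$ and $n^{-\gamma/(2d+3)}\le\sigma\le1$.
With probability $1-O(n^{-2})$, the summands of the form~\eqref{eq:waring} can be computed from its coefficients to $B$ binary digits in
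time polynomial in $n$ and $B$. This includes standard Gaussian vectors $a_j$.
\end{corollary}
\begin{proof}
With probability $1-O(n^{-2})$ we have $|a_j|\le\lceil\log n\rceil$ for all $j$. Conditioned on this event, the vectors
$a_j/\lceil\log n\rceil$ are independent, and their densities are at most $C(\sigma^{-1}\log n)^{2d+2}\le\Lambda$.
Apply Theorem~\ref{thm:main} with $B+O(n\log n)$ input digits.
\end{proof}

\begin{remark}
The factor $1/(d+1)$ is optimal. If $(d+1)M>N$, then the polynomial map from $\K^{(d+1)M}$ to $\K^N$ given by~\eqref{eq:waring}
has, off a null set, locally constant rank less than $(d+1)M$. Almost surely, a continuum of different sums then has the same moments.
\end{remark}

The remainder of this section proves Theorem~\ref{thm:main}. We assume~\eqref{eq:M} throughout.

\subsection{Random parameters, thin layers, and interpolation}\label{sub:layers}

We begin with two estimates on small values of polynomials.
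Let $P\ne0$ be a vector of polynomials on $\C^D$, let $u:=\log|P|$, and let $s>0$. For $0\le i\le D$ put
\begin{equation*}
 u_i(x):=\max\{u(y):y\in\C^D,\ |y_\nu-x_\nu|\le s\text{ for }\nu\le i,\ y_\nu=x_\nu\text{ for }\nu>i\},
\end{equation*}
and write $u^s:=u_D$ for the maximum over the full polydisc. Then $u=u_0\le u_1\le\dots\le u_D$.

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item[(i)] If $p\in\Pi_h$, $h\ge1$, and $\|p\|_h=1$, then $\E\,|p|_h(z_j)^{-1/(2h)}\le C\Lambda$.
\item[(ii)] Let $P$ have degree at most $\Delta$, and let $x_i$ run through an interval ($\K=\R$) or a square ($\K=\C$) of side $\ell$.
For almost all values in $\K$ of the other coordinates, the mean of $u_i-u_{i-1}$ is at most $C\Delta\sqrt{s/\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $I:=\{x\in\K:|x|\le1\}$. Every nonzero polynomial $\lambda$ of degree at most one satisfies
$\int_I(\max_I|\lambda|/|\lambda|)^{1/2}\le C$. Factoring a univariate polynomial $g$ of degree at most $h$ and using H\"older's inequality gives
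\begin{equation*}
 \int_I|g|^{-1/(2h)}\le C|g(x^*)|^{-1/(2h)}\qquad\text{for every }x^*\in I .
\end{equation*}
Take a point of the unit sphere at which $|p^{\mathrm h}|\ge1$ and apply this inequality to one variable after the other.
We obtain $\int_{I^{d+1}}|p^{\mathrm h}|^{-1/(2h)}\le C$. The claim follows from $|p|_h(z_j)\ge|p^{\mathrm h}(a_j)|$.

(ii) As a function of $x_i\in\C$, $v:=u_{i-1}$ is subharmonic and at most $\Delta\log(1+|x_i|)+O(1)$.
For almost all values of the other coordinates it is not identically $-\infty$.
Its Riesz measure $\mu$ then has mass at most $\Delta$, and Hadamard's representation~\cite[Chapter~4]{HK} reads
$v(x+y)-v(x)=\int\log|1+y/(x-\zeta)|\,\mathrm d\mu(\zeta)$ whenever $v(x)$ is finite.
For $|y|\le s$ the integrand is at most $\sqrt{s/|x-\zeta|}$, whose mean with respect to $x$ is at most $C\sqrt{s/\ell}$.
\end{proof}

The next lemma holds for all small subsets of $\Omega$ at once. A union bound controls three quarters of the singular values of each
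Vandermonde matrix, and doubling the degree takes care of the rest.

\begin{lemma}\label{lem:subsets}
With probability $1-O(n^{-2})$, for all $1\le h\le n/2$, every $X\subset\Omega$ with $|X|\le N_h$ is
$(2h,\exp(Ch\log^2n))$-interpolating.
\end{lemma}
\begin{proof}
Let $A_X\colon\Pi_h\to\C^X$ be the map $p\mapsto(p(z)/\jp z^h)_{z\in X}$. Its rows have norm $\sqrt{N_h}$.
Let $X$ belong to a fixed set of $k\le N_h$ indices.
The volume $\vol A_X:=\det(A_XA_X^*)^{1/2}$ is the product of the distances of each row from the span of the preceding rows.
The distance for the point $z$ is at least $|p|_h(z)$, where $p$ is any polynomial of norm one vanishing at the preceding points.
Lemma~\ref{lem:small}(i) and independence give $\E(\vol A_X)^{-1/(2h)}\le(C\Lambda)^k$.
There are at most $N^k$ index sets of size $k$. By Markov's inequality, with probability $1-O(n^{-2})$ we have
$\vol A_X\ge n^{-Ch|X|}$ for all $h$ and all such $X$. All singular values are at most $N$. Hence
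\begin{equation}\label{eq:threequarters}
 A_X\text{ has at least }\tfrac34|X|\text{ singular values}\ge\sigma:=n^{-Ch},
\end{equation}
with a larger constant $C$.

Now fix $X$ and $\omega\in\C^X$ with $\|\omega\|_\infty=1$. Let $G(p):=\sum_z\omega_zp(z)/\jp z^{2h}$ on $\Pi_{2h}$, and let $\|G\|$ be its norm with respect to
$\sup|p|_{2h}$. The bilinear form $G(pg)$ on $\Pi_h$ has the matrix $A_X^\top\diag(\omega)A_X$, and its norm is at most $N\|G\|$ by~\eqref{eq:norms}.
Put $\tau:=\sigma^2/(3N^2)$ and $X_i:=\{z\in X:|\omega_z|\ge\tau^i\}$.

The part of the matrix that comes from $X_i$ has at least $|X_i|/2$ singular values $\ge\tau^i\sigma^2$.
This follows from~\eqref{eq:threequarters} for $A_{X_i}$ and its transpose, because two subspaces of $\C^{X_i}$ of dimension at least
$\frac34|X_i|$ meet in dimension at least $\frac12|X_i|$.
The part that comes from $X\setminus X_{i+1}$ has norm at most $N^2\tau^{i+1}$.
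If $\|G\|\le\tau^{i+1}$, the first part is therefore within $2N^2\tau^{i+1}<\tau^i\sigma^2$ of a matrix of rank at most $|X_{i+1}\setminus X_i|$.
This forces $|X_{i+1}|\ge\frac32|X_i|$.
Since $1\le|X_i|\le N$, we conclude $\|G\|\ge\tau^{C\log n}$.
Thus each functional $G\mapsto\omega_z$ has norm at most $\exp(Ch\log^2n)$, and the Hahn--Banach theorem provides $L_z$.
\end{proof}

The following result is where the randomness of the lengths $|a_j|$ is used. It holds for all $P$ simultaneously, so $P$ may depend on the data.

\begin{thm}\label{thm:layer}
With probability $1-O(n^{-2})$ the following holds. Let $P\ne0$ be any vector of forms of degree $n$ on $\C^{d+1}$, let $\theta>0$, and put
\begin{equation*}
 V_j:=\max\{|P(x)|:x\in\C^{d+1},\ \|x-a_j\|_\infty\le r\} .
\end{equation*}
Then the \emph{layer} $X:=\{z_j:R^{-8}\theta\le V_j\le R^8\theta\}$ is $(k_0,\kappa)$-interpolating with $\kappa\lesssim1$.
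\end{thm}
\begin{proof}
Partition $\K^{d+1}$ into cubes $Q$ of side $s:=n^{-1/4}$. Their volume satisfies $N|Q|\ge Ns^{2d+2}\ge\sqrt n/C$.
By Chernoff's bound we may assume that each cube contains at most $2\Lambda N|Q|$ of the $a_j$.
We also assume the conclusion of Lemma~\ref{lem:subsets}. The rest of the proof is deterministic.

Let $u:=\log|P|$ and $g:=u^{6s}-u$. If $x$ lies in the cube of $a_j$, then
\begin{equation*}
 u(x)\le u^{2s}(a_j)\le u^{4s}(a_j)\le u(x)+g(x).
\end{equation*}
By the three circles theorem, $u^\tau(a_j)$ is convex in $\log\tau$. Hence $u^{2s}(a_j)-u^r(a_j)\le g(x)\log_2(1/r)$, and so
$|\log V_j-u(x)|\le g(x)\log_2(1/r)$. If $z_j\in X$, every $x$ in the cube of $a_j$ therefore satisfies
\begin{equation}\label{eq:alt}
 g(x)\ge\frac{\log R}{\log_2(1/r)}\qquad\text{or}\qquad|u(x)-\log\theta|\le9\log R .
\end{equation}

Fix $y\in\K^d$. We bound the volume of the union of the cubes of all $a_j$ with $z_j\in X$ and $\dist(z_j,y)\le\rho$.
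These cubes lie in the ball $|x|\le2$, over which the integral of $g$ is at most $Cn\sqrt s$ by Lemma~\ref{lem:small}(ii).
So the first alternative in~\eqref{eq:alt} holds on a set of volume at most $Cn^{-1/8+2\beta}\log^3n\le b^{d+1}$.
The cubes with $|a_j|<\sqrt s$ have total volume at most $Cs^{(d+1)/2}\le b^{d+1}$.
The other cubes lie in the cone of lines within distance $2\rho$ of $\K(1,y)$.
Since $u(\tau x)=u(x)+n\log\tau$, the second alternative holds on an interval of length at most $Cb$ on each ray, and thus on a part of this cone of
volume at most $Cb^{d+1}$. Altogether,
\begin{equation*}
 |\{z\in X:\dist(z,y)\le\rho\}|\le C\Lambda Nb^{d+1}\le N_h\qquad\text{for some }h\le Cnb(\Lambda b)^{1/d}.
\end{equation*}
As $(\Lambda b)^{1/d}=n^{-\gamma-\gamma/d}$, we have $h\log^2n=o(k_0b)=o(\log R)$.

For $z\in X$, take the polynomial $L_z\in\Pi_{2h}$ that Lemma~\ref{lem:subsets} provides for the points of $X$ within distance $\rho$ of $z$.
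Multiply it by the peak polynomial~\eqref{eq:peak} of degree $k_0-2h$ at $z$.
At the remaining points of $X$, the normalized values of the product are at most $2\exp(Ch\log^2n-k_0b/4)\le1/(2N)$.
The claim follows from (I1).
\end{proof}

\subsection{Double zeros, visible terms, and stability}\label{sub:vis}

From now on we consider degrees $m$ with $n-n^{1-\gamma}/d\le m-1<n$. For these,
\begin{equation}\label{eq:room}
 N_{m-1}\ge\Big(\frac{m-1}n\Big)^dN\ge(1-n^{-\gamma})N\ge(d+1)M .
\end{equation}

\begin{definition}
For $S\subset\{1,\dots,M\}$, the \emph{visibility} of the $j$-th term is
\begin{equation*}
 W_j(S,m):=\alpha_j^n\jp{z_j}^{n-m}\max\{|p(z_j)|:p\in\Pi_m,\ \|p\|_m\le1,\ p\text{ singular at }z_i\text{ for }i\in S\setminus\{j\}\}.
\end{equation*}
\end{definition}

The visibility does not increase when $S$ grows. It is at most $\sqrt N$, since $\alpha_j\jp{z_j}=|a_j|\le1$.

\begin{lemma}\label{lem:crude}
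There are integers $C_0,C_1\ge1$ such that, with probability $1-O(n^{-2})$, for all $i\ne j$, $S$, and $m$,
\begin{equation*}
 \alpha_j\ge n^{-C_0},\qquad\jp{z_j}\le n^{C_0},\qquad|z_i-z_j|\ge n^{-C_0},\qquad W_j(S,m)\ge w:=n^{-C_1n}.
\end{equation*}
\end{lemma}
\begin{proof}
The first and the third bound follow from the bound on the densities, and the first implies the second.
By~\eqref{eq:room}, there is a $p\in\Pi_m$ of norm one, independent of $a_j$, which is singular at all $z_i$ with $i\ne j$.
Lemma~\ref{lem:small}(i) gives $|p|_m(z_j)\ge n^{-Cn}$ with probability $1-O(n^{-d-3})$, and
$W_j(S,m)\ge|a_j|^n|p|_m(z_j)$ for every $S$. A union bound over $j$ and $m$ completes the proof.
\end{proof}

Let $T$ be the least integer with $R^{-T}\le w^7$, so that $T=O(n^\beta\log n)$. With an integer $C_2$ to be fixed in the next lemma, put
\begin{equation*}
 \theta_t:=R^{-t},\qquad m_t:=n-2k_0-2-2t,\qquad r_t:=n^{-C_2t},\qquad t=0,\dots,T+1 .
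\end{equation*}
All degrees $m_t$ satisfy~\eqref{eq:room}, and $r\le r_{T+1}^2$.
Let $W_j^{[t]}(S,m)$ be the visibility computed after all real coordinates of all pairs $(z_i,\alpha_i)$ have been rounded down to the grid $r_t\Z$.
The algorithm will find the terms in the order given by
\begin{equation}\label{eq:St}
 S_0:=\emptyset,\qquad S_{t+1}:=S_t\cup\{j:W_j^{[t+1]}(S_t,m_{t+1})\ge\theta_{t+1}\}.
\end{equation}
The grids are nested, so $S_t$ depends only on the cells of side $r_t$ that contain the pairs $(z_i,\alpha_i)$.
This is the purpose of the rounding: the choice of $S_t$ leaves the randomness below the scale $r_t$ untouched.

\begin{lemma}\label{lem:stable}
If $C_2$ is large enough, then the following holds with probability $1-O(n^{-2})$.
\begin{enumerate}
\item[(i)] For all $t\le T$, all $j$, and $m\in\{m_t,m_{t+1}\}$, the number $W_j(S_t,m)$ changes at most by a factor $C$ in either direction if, with $S_t$ kept fixed,
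$\alpha_j$ and all coordinates of all $z_i$ are moved by at most $2r_{t+1}$. The $z_i$ may be moved within $\C^d$.
\item[(ii)] All real coordinates of all $(z_j,\alpha_j)$ have distance at least $r$ from $r_{T+1}\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work on the event of Lemma~\ref{lem:crude}. Claim (ii) fails with probability at most $n^Cr/r_{T+1}=O(n^{-2})$.

For (i), write $z=(z_1,\dots,z_M)\in\C^{dM}$.
Let $P_0(z)$ be the exterior product of the functionals $p\mapsto p(z_i)$ and $p\mapsto\partial_\nu p(z_i)$ on $\Pi_m$, for $i\in S_t\setminus\{j\}$ and $\nu=1,\dots,d$.
Let $P_1(z)$ be its exterior product with $p\mapsto p(z_j)$.
For fixed $S_t$, these are vectors of polynomials of degree at most $nN$. Wherever $P_0\ne0$, the maximum in the definition of $W_j$ equals $|P_1|/|P_0|$.

Neither vector vanishes identically. Indeed, given fewer than $M$ points, \eqref{eq:room} yields a nonzero $p\in\Pi_{m-1}$ that is singular at all of them.
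At a new point with $p\ne0$, the values and gradients of $p,Z_1p,\dots,Z_dp$ span $\C^{d+1}$.
By induction, there are $M$ points at which all values and first derivatives are independent functionals on $\Pi_m$.

Let $P$ be $P_0$ or $P_1$, let $u:=\log|P|$ and $s:=8r_{t+1}$, and write $u^s-u$ as the sum of the $dM$ differences $u_i-u_{i-1}$.
Consider a difference whose coordinate belongs to $z_l$, and fix all terms except the $l$-th.
On each cell of side $r_t$ for $(z_l,\alpha_l)$, the set $S_t$, and hence the polynomial $P$, does not change, so Lemma~\ref{lem:small}(ii) applies.
The density of $(z_l,\alpha_l)$ is at most $C\Lambda$, and the cells that meet $\{\jp{z_l}\le n^{C_0}\}$ have total volume at most $n^C$.
The expectation of $u^s(z)-u(z)$, restricted to our event, is therefore at most $n^C\sqrt{r_{t+1}/r_t}=n^{C-C_2/2}$, where $C$ does not depend on $C_2$.

We now choose $C_2$ large and apply Markov's inequality to the $4M(T+1)$ choices of $P$.
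With probability $1-O(n^{-2})$, each of them satisfies $|P|\le2|P(z)|$ on the polydisc of radius $8r_{t+1}$ about $z$.
By the Schwarz lemma, $|P-P(z)|\le\frac34|P(z)|$ on the polydisc of radius $2r_{t+1}$, so that $|P_1|/|P_0|$ changes there at most by a factor $8$.
For large $C_2$, the factor $\alpha_j^n\jp{z_j}^{n-m}$ changes at most by a factor $2$.
\end{proof}

From now on we assume the conclusions of Theorem~\ref{thm:layer} and of Lemmas~\ref{lem:crude} and~\ref{lem:stable}; no further probabilistic argument is needed.
Then $S_T=\{1,\dots,M\}$, because $\theta_T\le w^7$. Moreover,
\begin{align}
 W_j(S_t,m_{t+1})\lesssim W_j(S_t,m_t)&\lesssim\theta_t&&\text{for }j\notin S_t,\label{eq:unknown}\\
 W_j(S_t,m_{t+1})&\gtrsim\theta_{t+1}&&\text{for }j\in S_{t+1}\setminus S_t.\label{eq:new}
\end{align}
The first inequality in~\eqref{eq:unknown} uses $\|p\|_{m+2}\le\|p\|_m$ and $\jp{z_j}\lesssim1$.
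The second is clear for $t=0$. For $t\ge1$ it follows from $W_j(S_t,m_t)\le W_j(S_{t-1},m_t)$, \eqref{eq:St}, and Lemma~\ref{lem:stable}(i).
The last two also give~\eqref{eq:new}.

\subsection{The algorithm}\label{sub:alg}

Let $\tilde F$ be the functional defined by the numbers $\tilde f(k)$.
A polynomial $p\in\Pi_n$ is bounded by $C^n\|p\|_n$ on $[-1,1]^d$, and a Chebyshev expansion gives a bound of the same form for the sum of the moduli of its coefficients. Thus
\begin{equation*}
 |\tilde F(p)-F(p)|\le\eta\|p\|_n,\qquad\eta:=C^n\varepsilon .
\end{equation*}
We choose the constant in Theorem~\ref{thm:main} so large that $\varepsilon\le\eta\le w^9\le R^{-8}\theta_T$.

Fix $t\le T$, abbreviate $S:=S_t$ and $\theta:=\theta_t$, and suppose that we have estimates $y_j\in\K^d$ with
\begin{equation}\label{eq:close}
 \delta_j:=|y_j-z_j|\le3R^{-3},\qquad j\in S .
\end{equation}
For $m\in\{m_t,m_{t+1}\}$, let $U_m\ne\{0\}$ be the space of all $p\in\Pi_m$ that are singular at all $y_j$, $j\in S$.
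Let $P(x)$ consist of the tensors $p^{\mathrm h}(x)\,x^{\otimes(n-m)}$, where $p$ runs through an orthonormal basis of $U_m$, and let $V_j$ be as in Theorem~\ref{thm:layer}.
For $x=x_0(1,y)$ we have
\begin{equation*}
 |P(x)|=|x_0|^n\jp y^{n-m}\max\{|p(y)|:p\in U_m,\ \|p\|_m\le1\}.
\end{equation*}
If $\|x-a_j\|_\infty\le r$, then $(y,|x_0|)$ is within $r_{t+1}$ of $(z_j,\alpha_j)$. Lemma~\ref{lem:stable}(i), with $z_j$ moved to $y$ and the $z_i$, $i\in S\setminus\{j\}$, moved to $y_i$, gives
\begin{equation}\label{eq:VW}
 V_j\le CW_j(S,m),\qquad j=1,\dots,M .
\end{equation}
For $p\in U_m$ with $\|p\|_m\le1$, the polynomial $\varphi_j:=\hat f_j\jp{z_j}^{n-m}p$ is bounded by $2V_j$ on the polydisc of radius $r$ about $z_j$.
By Cauchy's estimates, its first and second derivatives are $\lesssim V_j$ on the polydisc of radius $r/2$. In particular,
\begin{equation}\label{eq:influence}
 |\varphi_j(z_j)|\lesssim V_j\quad\text{for all }j,\qquad\qquad|\varphi_j(z_j)|\lesssim\delta_j^2V_j\quad\text{for }j\in S .
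\end{equation}

\paragraph{Refinement.}
Let $m:=m_{t+1}$ and $j\in S$. Among all $p\in\Pi_m$ of norm one that are singular at the $y_i$, $i\in S\setminus\{j\}$, let $p_j$ maximize $|p(y_j)|$. Put
\begin{equation}\label{eq:refine}
 g_j:=p_je_{y_j}^{\,n-m-1},\qquad y_j^+:=\frac{(\tilde F(Z_\nu g_j))_{\nu=1}^d}{\tilde F(g_j)},\qquad c_j:=\frac{\tilde F(g_j)}{g_j(y_j)} .
\end{equation}
If $\K=\R$, we replace $y_j^+$ by its real part.

\begin{lemma}\label{lem:refine}
Assume~\eqref{eq:close}, let $j\in S$ and $W:=W_j(S,m_{t+1})$, and put
\begin{equation*}
 E:=\eta+\max_{i\in S}\delta_i^2W_i(S,m_t)+\max_{i\notin S}W_i(S,m_t),
\end{equation*}
where an empty maximum is zero. If $E\le R^{-1/2}W$, then $|y_j^+-z_j|\lesssim E/W$ and $|c_j/\hat f_j-1|\lesssim E/W+\delta_j$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:stable}(i), we have $|\hat f_jp_j(y_j)|\jp{z_j}^{n-m}\ge W/C$, and $|p_j|\le C|p_j(y_j)|$ on the polydisc of radius $r$ about $z_j$.
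Cauchy's estimate gives $|p_j(z_j)/p_j(y_j)-1|\lesssim\delta_j$. The same bound holds for the power of $e_{y_j}$, and hence for $g_j$. Thus
$|\hat f_jg_j(z_j)|\gtrsim W$.

For $i\ne j$, choose a coordinate $\nu$ with $|z_{i,\nu}-y_{j,\nu}|\gtrsim1$.
The polynomial $p:=(Z_\nu-y_{j,\nu})^2p_j$ belongs to $U_{m_t}$, since $m_t=m+2$, and has norm $\lesssim1$.
By~\eqref{eq:VW} and~\eqref{eq:influence} for the degree $m_t$,
\begin{equation*}
 |\hat f_ig_j(z_i)|\lesssim|\hat f_ip(z_i)|\jp{z_i}^{n-m_t}\lesssim E .
\end{equation*}
Since $M$, $\jp{z_i}$, $\|g_j\|_n$, and $\|Z_\nu g_j\|_n$ are all $\lesssim1$, the numbers $\tilde F(g_j)$ and $\tilde F(Z_\nu g_j)$, $\nu=1,\dots,d$, differ from
$\hat f_jg_j(z_j)$ and $z_{j,\nu}\hat f_jg_j(z_j)$ by $\lesssim E$. Both claims follow by division.
\end{proof}

No condition number of the interpolation problem appears in this lemma. The price is that the degree drops by two in each round.

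\paragraph{Detection.}
Let $m:=m_{t+1}$, $q:=n-m$, and $k:=k_0+1$, so that $q-k\ge k_0$.
Take an orthogonal basis of $U_m$ with norms in $[\frac12,1]$, and do the following for each of its elements $p$.
Define the functional $G(g):=\tilde F(pg)/\theta$ on $\Pi_q$, the Hankel operator $H\colon\Pi_k\to\Pi_{q-k}^*$, $Hg:=G(g\,\cdot)$, and
\begin{equation*}
 \chi(y):=\max\{|g|_k(y):g\in\Pi_k,\ \|g\|_k^2+R^{16}\|Hg\|^2\le1\}.
\end{equation*}
The role of the common roots of the kernel of $H$ is taken by the set
\begin{equation*}
 \mathcal N:=\{y\in\K^d:\jp y\le n^{C_0},\ \chi(y)\le R^{-4}\}.
\end{equation*}
Compute, to accuracy $R^{-4}$, finitely many points of $\mathcal N$ which meet every connected component.
Of points closer to each other than $R^{-2}$ keep only one, and call the result $Y$.
For $y\in Y$, let $L_y\in\Pi_q$ be the polynomial of least norm with $L_y(y)=\jp y^q$ that vanishes on $Y\setminus\{y\}$.
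If $|G(L_y)|\ge R^{-2}$ and $|y-y_j|\ge R^{-2}$ for all $j\in S$, then \emph{report} the pair
\begin{equation*}
 (y,c),\qquad c:=\frac{\tilde F(pL_y)}{p(y)L_y(y)} .
\end{equation*}

\begin{lemma}\label{lem:detect}
Let $t<T$. Assume~\eqref{eq:close} and $\delta_jW_j(S,m_{t+1})\lesssim\theta$ for all $j\in S$.
Then every reported pair satisfies $|y-z_j|\le R^{-3}$ and $|c/\hat f_j-1|\lesssim R^{-1}$ for some $j\notin S$,
and every $j\in S_{t+1}\setminus S$ occurs in this way.
\end{lemma}
\begin{proof}
Put $\omega_j:=\varphi_j(z_j)/\theta$. Up to a functional of norm $\lesssim R^{-8}$, we have $G(g)=\sum_j\omega_jg(z_j)/\jp{z_j}^q$. We claim that
\begin{equation}\label{eq:omega}
 |\omega_j|\lesssim\min\{V_j/\theta,\ \theta/V_j\}\le1,\qquad j=1,\dots,M .
\end{equation}
The bound $V_j/\theta$ is contained in~\eqref{eq:influence}.
For $j\notin S$ it implies the other one, as $V_j\lesssim\theta$ by~\eqref{eq:unknown} and~\eqref{eq:VW}.
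For $j\in S$, insert $\delta_j\lesssim\theta/V_j$ into the second part of~\eqref{eq:influence}.

Let $X$ be the layer of Theorem~\ref{thm:layer}. By~\eqref{eq:omega}, the terms outside $X$ also contribute to $G$ only a functional of norm $\lesssim R^{-8}$.
For $y\notin X$, the polynomial $g$ from (I2) has $\|g\|_k\lesssim1/\dist(y,X)$ and $\|Hg\|\lesssim R^{-8}\|g\|_k$. Hence
\begin{equation*}
 \chi(y)\gtrsim\dist(y,X).
\end{equation*}
For $z_j\in X$ and any $g\in\Pi_k$, apply $Hg$ to the interpolating polynomial of degree $q-k$ for $z_j$ in $X$.
This gives $|\omega_j|\,|g|_k(z_j)\lesssim\|Hg\|+R^{-8}\|g\|_k$, and hence
\begin{equation*}
 |\omega_j|\,\chi(z_j)\lesssim R^{-8}.
\end{equation*}
So every point of $\mathcal N$ has Euclidean distance $\lesssim R^{-4}$ from $X$, and $\mathcal N$ contains every $z_j$ with $|\omega_j|\ge R^{-3}$.
The parameters are $n^{-C_0}$-separated. Thus $Y$ consists of exactly one approximation, with error at most $R^{-3}$, of each point of some subset of $X$,
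and this subset contains all $z_j$ with $|\omega_j|\ge R^{-3}$.

By Bernstein's inequality and (I1), the set $Y$ is $(q,\kappa)$-interpolating with $\kappa\lesssim1$, so $\|L_y\|_q\lesssim1$.
If $y\in Y$ approximates $z_j$, Bernstein's inequality and~\eqref{eq:omega} give
\begin{equation}\label{eq:weight}
 |G(L_y)-\omega_j|\lesssim R^{-3}.
\end{equation}
If $y$ is reported, then $j\notin S$ and $|\omega_j|\ge R^{-2}/2$.
The bound on the derivatives of $\varphi_j$ yields $|p(y)/p(z_j)-1|\lesssim R^{-3}V_j/(\theta|\omega_j|)\lesssim R^{-1}$.
The estimate for $c$ now follows from
\begin{equation*}
 \frac c{\hat f_j}=\frac{G(L_y)}{\omega_j}\cdot\frac{p(z_j)}{p(y)}\cdot\frac{\jp{z_j}^q}{\jp y^q}.
\end{equation*}
Finally, let $j\in S_{t+1}\setminus S$. By~\eqref{eq:new} and Lemma~\ref{lem:stable}(i), one of the at most $N$ basis elements $p$ has $|\omega_j|\gtrsim R^{-1}$.
For this $p$, the set $Y$ contains an approximation of $z_j$, which is reported by~\eqref{eq:weight}.
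\end{proof}

The two steps are combined in Algorithm~\ref{alg:main}. Each entry of its list consists of a first estimate $y_j^0$, a current estimate $y_j$,
and the pair $(z_j,\alpha_j)$ rounded down to the grid $r_{T+1}\Z$.

\begin{algorithm}[ht]
\caption{Multivariate Prony method up to the generic rank.}\label{alg:main}
Input: $n$, $B$, and $\tilde f(k)$ for $\|k\|_1\le n$.

\smallskip
Start with the empty list. For $t=0,\dots,T-1$:
\begin{enumerate}
\item Compute $y_j^+$ for all entries by~\eqref{eq:refine} and round it to accuracy $\theta_t$.
Then set $y_j:=y_j^+$ if $y_j^+$ is defined and $|y_j^+-y_j^0|\le2R^{-3}$, and $y_j:=y_j^0$ otherwise.
\item Run the detection. Of reported pairs whose points are closer than $R^{-2}$, keep one.
\item Apply the test in~\eqref{eq:St} to each remaining pair $(y,c)$, with $(y,|c|^{1/n})$ in place of $(z_j,\alpha_j)$.
Then append all pairs that pass to the list, with $y_j:=y_j^0:=y$.
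\end{enumerate}
With $t=T$, repeat $B$ times: replace all $y_j$ by $y_j^+$, rounded to accuracy $\varepsilon$.

\smallskip
Output: the points $y_j$ and the numbers $c_j$ computed from them by~\eqref{eq:refine}.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction that, after $t$ rounds, the list corresponds to $S_t$, the rounded pairs are correct, and
\begin{equation}\label{eq:inv}
 |y_j^0-z_j|\le R^{-3},\qquad\delta_j\le3R^{-3},\qquad\delta_j^2W_j(S_t,m_t)\le\theta_t,\qquad j\in S_t .
\end{equation}
There is nothing to show for $t=0$. Assume the claim for some $t<T$, and write $W_j:=W_j(S_t,m_{t+1})$.

If Step~1 accepts $y_j^+$, its error is at most $3R^{-3}$. If a defined $y_j^+$ is rejected, its error exceeds $R^{-3}$, so that $y_j^0$ is the better estimate.
Hence the new error $\delta_j$ is at most $3R^{-3}$ and at most the error of $y_j^+$.
By~\eqref{eq:inv} and~\eqref{eq:unknown}, we have $E\lesssim\theta_t$ in Lemma~\ref{lem:refine}.
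If $W_j\ge R\theta_t$, that lemma shows that the new error satisfies
\begin{equation}\label{eq:after}
 \delta_jW_j\lesssim\theta_t ;
\end{equation}
the rounding does no harm because $W_j\le\sqrt N$. If $W_j<R\theta_t$, then~\eqref{eq:after} follows from $\delta_j\le3R^{-3}$.

Thus Lemma~\ref{lem:detect} applies in Step~2. Each reported pair determines $(z_j,\alpha_j)$ with an error $\lesssim R^{-1}$, which is less than $r$.
By Lemma~\ref{lem:stable}(ii), it is rounded correctly on all grids. The test for $j$ in~\eqref{eq:St} involves only the rounded pairs with indices in $S_t\cup\{j\}$.
So Step~3 produces exactly $S_{t+1}$.
For old and new entries alike, \eqref{eq:after} and~\eqref{eq:unknown} give
\begin{equation*}
 \delta_j^2W_j(S_{t+1},m_{t+1})\le\delta_j^2W_j\lesssim R^{-3}\theta_t=R^{-2}\theta_{t+1}.
\end{equation*}
This proves~\eqref{eq:inv} for $t+1$. Since~\eqref{eq:inv} contains no implicit factors, nothing accumulates over the rounds.

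After $T$ rounds the list contains all terms, and $\delta:=\max_j\delta_j\le(\theta_T/w)^{1/2}\le w^3$.
Now $E\lesssim\delta^2+\eta$ and $W\ge w$ in Lemma~\ref{lem:refine}. Each of the final steps, including its rounding, therefore replaces $\delta$ by at most
\begin{equation*}
 w^{-2}(\delta^2+\eta)\le w\delta+w^{-2}\eta\le w^3 .
\end{equation*}
After $B$ steps we have $\delta\le3w^{-2}\eta$, and Lemma~\ref{lem:refine} gives $|c_j/\hat f_j-1|\le w^{-3}\eta$. This is the asserted accuracy.

It remains to count bit operations. All stored numbers are rounded and have $O(n\log n+B)$ bits.
The inner products of the monomials are rational numbers of polynomial size.
The polynomials $g_j$ and $L_y$ are needed only up to scalar factors, and all comparisons can be made between squares.
Thus these polynomials, the bases of $U_m$, and the squared visibilities are obtained by exact linear algebra over $\mathbb Q(\mathrm i)$ in dimension at most $N$.
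The number $|c|^{1/n}$ is rounded by bisection.

The function $\jp y^{2k}\chi(y)^2$ is a Hermitian form in the monomials of $y$, given by the inverse of a positive definite rational matrix.
Hence $\mathcal N$ is defined by two polynomial inequalities of degree at most $2n$ in at most $2d$ real variables.
For a fixed number of variables, points in every connected component of such a set can be computed in time polynomial in the degree, the bit size of the coefficients,
and the number of requested digits~\cite[Chapters~11 and~13]{BPR}.
There are $T+B$ rounds, so the total cost is at most $(nB)^C$. On all other inputs the algorithm is stopped after this time.
\end{proof}

\section{Other approaches}\label{sect:other}

The kernel method of~\cite{KPRO}, in the total degree form given there in a remark, corresponds to the catalecticant method for Waring decomposition~\cite{IK}.
Oeding and Ottaviani~\cite{OO} extend its range by flattenings built from vector bundles, and Laface, Massarenti, and Rischter~\cite{LMR} by intersecting spaces of partial derivatives with secant varieties.
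Brachat, Comon, Mourrain, and Tsigaridas~\cite{BCMT} treat larger ranks by solving polynomial equations for missing moments, and they ask for the complexity of their method.
Shi, Lindberg, and Kileel~\cite{SLK} identify cases in which this extension is efficient.
For fixed $d$ and growing $n$, we are not aware of a polynomial time guarantee for any of these methods that exceeds~\eqref{eq:barrier} by a constant factor.
For flattenings from vector bundles there is also a known obstruction. Their rank bounds are bounds on the cactus rank~\cite{Ga}, which is at most $(2^{1-d}+o(1))N$ for every form~\cite{BR}.
For $d\ge4$, Theorem~\ref{thm:main} goes beyond this value.

That $N/(d+1)$ is the threshold for generic uniqueness is due to Alexander and Hirschowitz~\cite{AH} and to Chiantini, Ottaviani, and Vannieuwenhoven~\cite{COV}.
Double zeros enter their work, as they enter ours, because they describe the tangent spaces of secant varieties. Our proof does not use their theorems.
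The perturbation model of Corollary~\ref{cor:smoothed} follows Bhaskara, Charikar, Moitra, and Vijayaraghavan~\cite{BCMV}, who study the opposite regime of fixed order and many variables.

If moments of order comparable to $M$ are available, one can sample along lines. Cuyt and Lee~\cite{CL} recover generic sums from $(d+1)M$ such samples, and
Diederichs, Kolountzakis, and Papageorgiou~\cite{DKP} show that $O(M\log^{d-1}M)$ fixed samples determine every sum with parameters on the torus.
In our setting the order is only $O(M^{1/d})$.
For separated parameters on the torus, low order moments allow for reconstruction with far smaller noise amplification than here, see~\cite{CF,KMPO,CM,FL}.
These guarantees require a number of moments per term that is larger than $d+1$.

Several ideas in Section~\ref{sect:main} have relatives elsewhere.
Finding components in the order of their size is successive cancellation, which attains capacity for sparse superposition codes with a designed power allocation~\cite{JB}.
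Here the differences in size are not designed but come from the perturbation, and they change as the algorithm proceeds.
The function $\chi$ is a regularized form of the MUSIC function~\cite{Sc}, and (I2) is a quantitative form of the passage from interpolation to common roots in~\cite{KMPO}.
The rounding in~\eqref{eq:St} limits the information that one round passes to the next, a device familiar from adaptive data analysis~\cite{DFHPRR}.

\section{Examples}\label{sect:ex}

Our results are asymptotic, the exponent $\gamma$ has not been optimized, and we report no numerical experiments. The following examples indicate the scope of Theorem~\ref{thm:main}.

\begin{example}[Number of terms]
For Gaussian linear forms in three variables, the admissible number of terms grows, to leading order, from $n^2/8$ in~\eqref{eq:barrier} to $n^2/6$.
In four variables it grows from $n^3/48$ to $n^3/24$. In general the gain is the factor $2^d/(d+1)$, which is about $93$ for $d=10$.
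\end{example}

\begin{example}[Coefficients]
Let the $z_j$ be uniform in the unit ball of $\K^d$ and let the $|\hat f_j|^{1/n}$ be uniform in $[1-n^{-\gamma/2},1]$, all independent.
Then $2^{-n}f$ is admissible. In contrast, sums whose coefficients all have the same modulus, and sums with parameters exactly on the torus, are not admissible.
The proof of Theorem~\ref{thm:layer} does not apply to them.
\end{example}

\begin{example}[Precision]
Let the $a_j$ be uniform in the unit ball and let $M$ be proportional to $N$.
With probability tending to one, some $a_j$ has length at most $n^{-1/4}$, and deleting this term changes no moment by more than $n^{-n/4}$.
Hence every method needs of the order $n\log n$ correct digits, and the precision required in Theorem~\ref{thm:main} is optimal up to the value of $C$.
\end{example}

\section{Summary}\label{sect:sum}

In every fixed dimension, a randomly perturbed exponential sum can be reconstructed in polynomial time from asymptotically one low order moment per unknown,
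as in the univariate method of de~Prony. Equivalently, for perturbed sums of powers in a fixed number of variables,
efficient decomposition and uniqueness have the same threshold to leading order.

It remains open whether the same is true for all sums outside an algebraic subset, for perturbations of arbitrary inverse polynomial size, or for ranks between~\eqref{eq:M} and the generic rank.

\begin{thebibliography}{99}\small
\bibitem{AH} J.~Alexander and A.~Hirschowitz. Polynomial interpolation in several variables. \emph{J. Algebraic Geom.}, 4, 1995.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
\bibitem{BR} A.~Bernardi and K.~Ranestad. On the cactus rank of cubic forms. \emph{J. Symbolic Comput.}, 50, 2013.
\bibitem{BCMV} A.~Bhaskara, M.~Charikar, A.~Moitra, and A.~Vijayaraghavan. Smoothed analysis of tensor decompositions. In \emph{Proc. STOC}, 2014.
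\bibitem{BCMT} J.~Brachat, P.~Comon, B.~Mourrain, and E.~Tsigaridas. Symmetric tensor decomposition. \emph{Linear Algebra Appl.}, 433, 2010.
\bibitem{CF} E.~J.~Cand\`es and C.~Fernandez-Granda. Towards a mathematical theory of super-resolution. \emph{Comm. Pure Appl. Math.}, 67, 2014.
\bibitem{CM} S.~Chen and A.~Moitra. Algorithmic foundations for the diffraction limit. In \emph{Proc. STOC}, 2021.
\bibitem{COV} L.~Chiantini, G.~Ottaviani, and N.~Vannieuwenhoven. On generic identifiability of symmetric tensors of subgeneric rank. \emph{Trans. Amer. Math. Soc.}, 369, 2017.
\bibitem{CL} A.~Cuyt and W.-s.~Lee. Multivariate exponential analysis from the minimal number of samples. \emph{Adv. Comput. Math.}, 44, 2018.
\bibitem{DKP} B.~Diederichs, M.~N.~Kolountzakis, and E.~Papageorgiou. How many Fourier coefficients are needed? arXiv:2107.10348.
\bibitem{DFHPRR} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi, O.~Reingold, and A.~Roth. Generalization in adaptive data analysis and holdout reuse. In \emph{Proc. NIPS}, 2015.
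\bibitem{FL} A.~Fannjiang and W.~Li. Multidimensional Gradient-MUSIC: A global nonconvex optimization framework for optimal resolution. arXiv:2603.27379.
\bibitem{Ga} M.~Ga\l\k{a}zka. Vector bundles give equations of cactus varieties. \emph{Linear Algebra Appl.}, 521, 2017.
\bibitem{HK} W.~K.~Hayman and P.~B.~Kennedy. \emph{Subharmonic Functions, Vol.~I}. Academic Press, 1976.
\bibitem{IK} A.~Iarrobino and V.~Kanev. \emph{Power Sums, Gorenstein Algebras, and Determinantal Loci}. Lecture Notes in Math. 1721, Springer, 1999.
\bibitem{JB} A.~Joseph and A.~R.~Barron. Fast sparse superposition codes have near exponential error probability for $R<\mathcal C$. \emph{IEEE Trans. Inform. Theory}, 60, 2014.
\bibitem{KMPO} S.~Kunis, H.~M.~M\"oller, T.~Peter, and U.~von der Ohe. Prony's method under an almost sharp multivariate Ingham inequality. \emph{J. Fourier Anal. Appl.}, 24, 2018.
\bibitem{KPRO} S.~Kunis, T.~Peter, T.~R\"omer, and U.~von der Ohe. A multivariate generalization of Prony's method. \emph{Linear Algebra Appl.}, 490, 2016. arXiv:1506.00450.
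\bibitem{LMR} A.~Laface, A.~Massarenti, and R.~Rischter. Decomposition algorithms for tensors and polynomials. arXiv:2107.04097.
\bibitem{OO} L.~Oeding and G.~Ottaviani. Eigenvectors of tensors and algorithms for Waring decomposition. \emph{J. Symbolic Comput.}, 54, 2013.
\bibitem{Pr} G.~R.~de~Prony. Essai exp\'erimental et analytique. \emph{J. \'Ec. Polytech.}, 1, 1795.
\bibitem{Sc} R.~O.~Schmidt. Multiple emitter location and signal parameter estimation. \emph{IEEE Trans. Antennas Propag.}, 34, 1986.
\bibitem{SLK} B.~Shi, J.~Lindberg, and J.~Kileel. Efficient tensor decomposition via moment matrix extension. arXiv:2506.22564.
\end{thebibliography}

\end{document}
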